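\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb, booktabs, url}
\usepackage[margin = 1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\ZZ{\mathbb{Z}}
\def\x{\times}
\def\eps{\varepsilon}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\DeclareMathOperator{\len}{len}

\title{Constructing Sets with Prescribed Numbers of Sums and Differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Ruzsa's triangle inequalities relate the sizes of the pairwise sum sets and difference sets of finite sets of integers. We show that, for any number of sets, the best bound obtainable by chaining these inequalities is always sharp. In particular, $\abs{A-B} \le \abs{A+B}^3/(\abs A\abs B)$ is sharp. For two sets we show that there are no further nontrivial scale-invariant constraints, while for six sets there are.

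We also study the exponents comparing sums with differences. We prove that the exponent of Gyarmati, Hennecart, and Ruzsa equals $2 - 1/\rho$, where $\rho$ is the least number for which $\abs{A-B} \le \abs{A+B}^\rho$ always holds. We construct sets with $\abs{S-S} > \abs{S+S}^{1.2725}$, so the simplices of Hennecart, Robert, and Yudin are not optimal, and sets with $\abs{S+S} > \abs{S-S}^{1.176}$.
\end{abstract}


\section{Introduction}

For finite nonempty sets $A$ and $B$ of integers, write
\begin{align*}
	A + B &= \{a + b : a \in A,\ b \in B\}, \\
	A - B &= \{a - b : a \in A,\ b \in B\}.
\end{align*}
A set $S$ with $\abs{S+S} > \abs{S-S}$ is said to have more sums than differences (MSTD). Such sets were once thought to be exceptional, but Martin and O'Bryant \cite{MO} proved that they form a positive proportion of the subsets of a long interval. Large explicit families were built by Miller, Orosz, and Scheinerman \cite{MOS}, Zhao \cite{Zhao}, and Khan \cite{Khan}. A typical MSTD set has only a few more sums than differences. This leaves an older question: how far apart can the number of sums and the number of differences be?

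The basic restrictions are Ruzsa's triangle inequalities (see \cite{Ruzsa:survey, TV}), which say that
\begin{equation} \label{eq:triangle}
	\abs{B}\,\abs{A \pm C} \le \abs{A \pm B}\,\abs{B \pm C}
\end{equation}
for all eight choices of signs. For one set, with $\sigma = \abs{S+S}/\abs S$ and $\delta = \abs{S-S}/\abs S$, they give $\delta \le \sigma^2$ and $\sigma \le \delta^2$. Lattice simplices show that the first exponent is optimal, as was observed by Hennecart, Robert, and Yudin \cite{HRY}. The second exponent remained in doubt for a long time (see \cite{Staps}), until Lin and Li \cite{LL} recently proved that it is optimal too. For two sets, two applications of \eqref{eq:triangle} give Ruzsa's sum-difference inequality
\begin{equation} \label{eq:cubic}
	\abs{A - B} \le \frac{\abs{A+B}^3}{\abs A \abs B}.
\end{equation}
Thus $\abs A = \abs B = n$ and $\abs{A+B} \le Kn$ imply $\abs{A-B} \le K^3 n$. The one-set examples reach $K^{2-o(1)}n$, and we know of no earlier example with a larger exponent.

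In this paper we settle all sharpness questions of this kind. In Section \ref{sec:construction} we show that, for any number of sets, the best bound that follows from \eqref{eq:triangle} is attained up to a constant factor (Theorem \ref{thm:one}). In particular the exponent $3$ is optimal. For two sets we prove more. Up to a common scale and constant factors, the eight numbers $\abs A$, $\abs B$, $\abs{A \pm A}$, $\abs{A \pm B}$, $\abs{B \pm B}$ can be prescribed at will, subject only to \eqref{eq:triangle} and the trivial lower bounds (Theorem \ref{thm:all}). The analogous statement for six sets is false (Proposition \ref{prop:six}).

One can also compare sums and differences without dividing by the size of the set. Define
\[
	\rho_+ = \sup_S \frac{\log\abs{S+S}}{\log\abs{S-S}}, \qquad
	\rho_- = \sup_S \frac{\log\abs{S-S}}{\log\abs{S+S}}, \qquad
	\rho = \sup_{A,B} \frac{\log\abs{A-B}}{\log\abs{A+B}},
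\]
where the suprema run over sets of integers for which the denominators are nonzero. Following Gyarmati, Hennecart, and Ruzsa \cite{GHR}, fix $K > 1$ and let $\theta$ be the upper limit of $\log\abs{A-B}/\log\abs{A+B}$ over pairs with $\abs{A+B} \le K\abs A$ and $\abs A \to \infty$. Freiman and Pigarev \cite{FP} proved that $\rho_\pm \le 4/3$, and \cite{GHR} contains the bounds $\rho \le 3/2$ and $1.14465 < \theta \le 4/3$. The lower bound on $\theta$ has been raised several times \cite{GGTW, Gerbicz, Zheng}, reaching $1.173077$ in \cite{Zheng}; the later computer searches known to us \cite{repo} stay below $1.2$. The best earlier lower bounds that we know for the other exponents are $\rho_+ > 1.0305$, due to Penman and Wells \cite{PW}, and $\rho_- \ge \log(1+\sqrt2)/\log 2 = 1.27155\ldots$, which comes from the simplices of \cite{HRY}.

In Section \ref{sec:exponents} we prove that
\[
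	\theta = 2 - \frac1\rho, \qquad \rho_+ \ge \frac{3\rho-2}{2\rho-1}, \qquad \rho \ge \rho_- > 1.2725.
\]
Consequently $\theta > 1.214$ and $\rho_+ > 1.176$. The exact values of the exponents remain unknown, and we return to them in Section \ref{sec:conclusion}.


\section{Construction of sets with prescribed sums and differences} \label{sec:construction}

For a real number $t \ge 1$, let $[t] = \{0, 1, \dots, \ceil t - 1\}$. For a sign $\eps$, we write $A + \eps B$ for the corresponding sum set or difference set. The constants implied by $\ll$ and $\asymp$ are absolute unless we say otherwise. We will often work in $\ZZ^d$. This is harmless: if $M$ is large, then the map $(v_1, \dots, v_d) \mapsto \sum v_i M^i$ carries finitely many given finite sets into $\ZZ$ without changing their sizes or the sizes of their pairwise sum sets and difference sets.

Each of our sets will be the union of one \emph{thick} piece, which is a box, and a few \emph{thin} pieces. The thick piece determines the size of the set. The thin pieces have a negligible number of elements, but two of them can fill a very large box when they are combined with the right sign. Unions of a structured set and a sparse set go back to Ruzsa (see \cite{GHR, Ruzsa:survey}), and Lin and Li \cite{LL} used them in this sign-sensitive way for one set. What is new here is that different sets receive thick pieces of different shapes, placed in a chain between the thin pieces.

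The sensitivity to signs comes from the following classical example. Much stronger examples of the same flavor are in \cite{Haight, Kravitz, Ruzsa:more}, but we will not need them.

\begin{lemma} \label{lem:gadget}
For every $R \ge 1$ there are an integer $q$ and a set $Y \subset [q]$ with $\abs{Y - Y} = q$ and $\abs Y \le \abs{Y+Y} \le q/R$.
\end{lemma}

\begin{proof}
Let $q = 7^n$, and let $Y$ consist of the elements of $[q]$ whose base $7$ digits lie in $\{0,1,3\}$. These digits have the seven differences $-3, \dots, 3$ and only six sums. So $\abs{Y-Y} = 7^n$ and $\abs{Y+Y} = 6^n$, and we take $n$ large.
\end{proof}

As a first example, let $k$ be a positive integer, apply the lemma with $R = k^2$, and put
\begin{align*}
	A &= \bigl([q] \x [k] \x [k^2]\bigr) \cup \bigl(Y \x [k^3] \x \{0\}\bigr), \\
	B &= \bigl([q] \x [k^2] \x [k]\bigr) \cup \bigl(Y \x \{0\} \x [k^3]\bigr).
\end{align*}
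Then $\abs A = \abs B \asymp qk^3$. The three sums of pieces that involve a thick piece each have size $\asymp qk^4$. The two thin pieces have $\abs{Y+Y}k^6 \le qk^4$ sums, but they have $qk^6$ differences. So \eqref{eq:cubic} is sharp.

\begin{proposition} \label{prop:cubic}
For every positive integer $k$ there are sets $A, B \subset \ZZ$ of the same size $n$ with $\abs{A+B} \asymp kn$ and $\abs{A-B} \asymp k^3 n$.
\end{proposition}

To state the general result, we collect the known constraints in a definition.

\begin{definition}
An \emph{admissible table} of order $m$ consists of positive real numbers $a_i$ and $s_{ij}^\eps = s_{ji}^\eps$, for $1 \le i, j \le m$ and $\eps \in \{+,-\}$, such that
\begin{equation} \label{eq:admissible}
	a_i \le s_{ij}^{\eps} \qquad \text{and} \qquad a_j\, s_{ik}^{\eps} \le s_{ij}^{\eps'} s_{jk}^{\eps''}
\end{equation}
for all indices $i, j, k$, not necessarily distinct, and all signs $\eps, \eps', \eps''$. We write $t_{ij} = \min(s_{ij}^+, s_{ij}^-)$.
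\end{definition}

By \eqref{eq:triangle}, the numbers $a_i = \abs{A_i}$ and $s_{ij}^\eps = \abs{A_i + \eps A_j}$ always form an admissible table. A table stays admissible when all its entries are multiplied by the same positive number.

\subsection{Any Number of Sets}

Suppose that we know the ratios between the sizes of $A_1, \dots, A_m$, together with upper bounds on some of the ratios $\abs{A_i \pm A_j}/\abs{A_i}$, and that the pairs $\{i,j\}$ involved connect all the indices. The best bounds that can be deduced by repeated use of \eqref{eq:triangle} then form an admissible table. The next theorem says that none of them can be improved by more than a constant factor.

\begin{theorem} \label{thm:one}
Let an admissible table of any order $m$ be given, and fix one of its entries $s_{ik}^\eps$. Then there are $N > 0$ and finite sets $A_1, \dots, A_m \subset \ZZ$ such that
\[
	\abs{A_j} \asymp N a_j \quad \text{and} \quad \abs{A_j \pm A_l} \ll N s_{jl}^{\pm} \qquad \text{for all } j, l,
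\]
while $\abs{A_i + \eps A_k} \asymp N s_{ik}^\eps$.
\end{theorem}

\begin{proof}
Rescale so that all entries are at least $1$. Let $R$ be the largest entry, let $s = s_{ik}^\eps$, and take $q$ and $Y$ from Lemma \ref{lem:gadget}. Put $N = qR$ and
\[
	F_j = [q] \x [R a_j / t_{ij}] \x [t_{ij}], \qquad
	P = Y \x [R] \x \{0\}, \qquad
	Q = (-\eps Y) \x \{0\} \x [s].
\]
Note that $1 \le Ra_j/t_{ij} \le R$. Start with $A_j = F_j$ for every $j$, then add $P$ to $A_i$ and $Q$ to $A_k$. Since $\abs{F_j} \asymp Na_j$ and $\abs P, \abs Q \ll N$, the sets have the right sizes.

The sum or difference of two intervals has length comparable to the longer one. So, by \eqref{eq:admissible},
\begin{align*}
	\abs{F_j \pm F_l} &\ll N \max\Bigl(\frac{a_j}{t_{ij}}, \frac{a_l}{t_{il}}\Bigr) \max(t_{ij}, t_{il})
		= N \max\Bigl(a_j,\, a_l,\, \frac{a_j t_{il}}{t_{ij}},\, \frac{a_l t_{ij}}{t_{il}}\Bigr) \le N t_{jl}, \\
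	\abs{P \pm F_j} &\ll N t_{ij}, \\
	\abs{Q \pm F_j} &\ll N \frac{a_j}{t_{ij}} \max(s, t_{ij}) \le N t_{kj}.
\end{align*}
Among the thin pieces we have $\abs{P \pm P}, \abs{Q \pm Q} \ll N$, and
\[
	\abs{P - \eps Q} \ll \abs{Y+Y} Rs \le N, \qquad \abs{P + \eps Q} \asymp \abs{Y-Y} R s = Ns.
\]
Each set $A_j \pm A_l$ is a union of at most nine of these sets or their negatives, and the theorem follows.
\end{proof}

\subsection{Two Sets}

For two sets, all the entries can be attained at the same time.

\begin{theorem} \label{thm:all}
For every admissible table of order $2$ there are $N > 0$ and finite sets $A_1, A_2 \subset \ZZ$ such that
\[
	\abs{A_i} \asymp N a_i \qquad \text{and} \qquad \abs{A_i \pm A_j} \asymp N s_{ij}^\pm \qquad \text{for all } i, j \in \{1,2\}.
\]
\end{theorem}

In the previous proof the thick pieces depended on the chosen entry. Now one pair of thick pieces must serve all six entries $s_{ik}^\eps$. We first solve a model problem, in which sets of integers are replaced by unions of real intervals, addition by union, and the logarithm of the size by total length, denoted $\len$.

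Multiplying the table by $t_{12}/(a_1a_2)$, we may assume that $a_1 a_2 = t_{12}$. Then all entries are at least $1$. Put $\alpha_i = \log a_i$ and $\ell = \alpha_1 + \alpha_2 = \log t_{12}$, and let $E_1, E_2$ be disjoint intervals of lengths $\alpha_1, \alpha_2$.

\begin{lemma} \label{lem:model}
For each entry $s = s_{ik}^\eps$ with $i \le k$ there are sets $U$ and $V$, each a union of at most three intervals, such that $\len(U \cup V) = \log s$ and
\[
	\len(U \cup E_j) \le \log t_{ij}, \qquad \len(V \cup E_j) \le \log t_{kj} \qquad (j = 1, 2).
\]
\end{lemma}

\begin{proof}
If $\ell = 0$, then \eqref{eq:admissible} forces all entries to equal $1$, and we take $U = V = \emptyset$. So assume $\ell > 0$. For $0 \le \lambda \le 1$, a \emph{$\lambda$-exchange} of $E_i$ is a set $U$ consisting of a fraction $1 - \lambda$ of $E_i$, a fraction $\lambda$ of $E_{3-i}$, and a new interval of length $\lambda\alpha_i$ disjoint from everything else. It satisfies
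\[
	\len(U \cup E_i) = \alpha_i + \lambda \ell, \qquad \len(U \cup E_{3-i}) = \ell = \log t_{12}.
\]
So a $\lambda$-exchange of $E_i$ obeys the required inequalities as soon as $\alpha_i + \lambda\ell \le \log t_{ii}$. We will also use that $a_{3-i}\, s_{ii}^\pm \le t_{12}^2$, that is,
\begin{equation} \label{eq:self}
	\log s_{ii}^\pm \le \alpha_i + \ell.
\end{equation}

Suppose that $i = k$, and define $\lambda \ge 0$ by $\log s = \alpha_i + 2\lambda\ell$. Then $\lambda \le 1/2$ by \eqref{eq:self}, and $a_i s \le t_{ii}^2$ gives $\alpha_i + \lambda \ell \le \log t_{ii}$. Let $U$ and $V$ be $\lambda$-exchanges of $E_i$ that omit opposite ends of $E_i$ and contain opposite ends of $E_{3-i}$. Their union has length $\alpha_i + 2\lambda\alpha_{3-i} + 2\lambda\alpha_i = \log s$.

Suppose that $(i,k) = (1,2)$, and define $\lambda \ge 0$ by $\log s = \ell + \lambda\ell$. For $j = 1, 2$, the inequality $a_j s \le t_{jj} t_{12}$ gives $\alpha_j + \lambda\ell \le \log t_{jj}$, and then $\lambda \le 1$ by \eqref{eq:self}. Let $U$ be a $\lambda$-exchange of $E_1$ and $V$ a $\lambda$-exchange of $E_2$, chosen to be complementary inside $E_1 \cup E_2$. Their union has length $\ell + \lambda\alpha_1 + \lambda\alpha_2 = \log s$.
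\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $\tau = (i,k,\eps)$ run over the six triples with $i \le k$, and let $U_\tau, V_\tau$ be given by Lemma \ref{lem:model}. Cutting at all endpoints, we obtain a bounded number of disjoint intervals $I_1, \dots, I_d$ such that each of the sets $E_j, U_\tau, V_\tau$ is a union of some of them. For such a union $E$, let $X(E) \subset \ZZ^d$ be the box whose $r$th side is $[e^{\len I_r}]$ if $I_r \subset E$, and $\{0\}$ otherwise. Then
\[
	\abs{X(E)} \asymp e^{\len E} \qquad \text{and} \qquad \abs{X(E) \pm X(E')} \asymp e^{\len(E \cup E')}.
\]
Fix an integer $R \ge \exp(\sum_r \len I_r)$, so that all these sizes are $\ll R$, and take $q$ and $Y$ from Lemma \ref{lem:gadget}.

We use six more coordinates to keep the thin pieces for different $\tau$ from interacting. Choose six distinct three-element sets $J_\tau \subset \{1, \dots, 6\}$, all containing $1$, and let $J_\tau'$ be their complements. Two of these twelve sets cover $\{1, \dots, 6\}$ only if they are $J_\tau$ and $J_\tau'$ for some $\tau$. Let $L(J) \subset \ZZ^6$ be the box with side $[R]$ in the coordinates of $J$ and $\{0\}$ in the others. Put $N = qR^6$ and
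\begin{align*}
	F_j &= [q] \x [R]^6 \x X(E_j), \\
	P_\tau &= Y \x L(J_\tau) \x X(U_\tau), \\
	Q_\tau &= (-\eps Y) \x L(J_\tau') \x X(V_\tau).
\end{align*}
Start with $A_j = F_j$, and for each $\tau = (i,k,\eps)$ add $P_\tau$ to $A_i$ and $Q_\tau$ to $A_k$. The thin pieces have size $\ll qR^4$, so $\abs{A_j} \asymp Na_j$.

It remains to check the pairs of pieces. We have $\abs{F_j \pm F_l} \ll Nt_{jl}$, and Lemma \ref{lem:model} gives $\abs{P_\tau \pm F_j} \ll N t_{ij}$ and $\abs{Q_\tau \pm F_j} \ll N t_{kj}$. Two thin pieces, equal or not, that do not form a pair $\{P_\tau, Q_\tau\}$ have $\ll q \cdot R^5 \cdot R = N$ sums and differences. Finally,
\[
	\abs{P_\tau - \eps Q_\tau} \ll \abs{Y+Y} R^7 \le N, \qquad
	\abs{P_\tau + \eps Q_\tau} \asymp qR^6 e^{\len(U_\tau \cup V_\tau)} = N s_{ik}^\eps.
\]
So $A_i + \eps A_k$ is a union of boundedly many sets of size $\ll N s_{ik}^\eps$, and one of them has size $\asymp N s_{ik}^\eps$.
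\end{proof}

\begin{corollary}
Suppose that a product of real powers of $\abs A$, $\abs B$, $\abs{A \pm A}$, $\abs{A \pm B}$, $\abs{B \pm B}$, with exponents summing to zero, is bounded above over all finite nonempty $A, B \subset \ZZ$. Then the inequalities \eqref{eq:admissible} already imply that the product is at most $1$.
\end{corollary}

\begin{proof}
Suppose that the product exceeds $1$ on some admissible table. The $n$th powers of its entries form another admissible table. Applying Theorem \ref{thm:all} to it and letting $n \to \infty$ shows that the product is unbounded on sets.
\end{proof}

\subsection{Six Sets}

The restriction to one entry in Theorem \ref{thm:one} cannot be dropped in general.

\begin{proposition} \label{prop:six}
The statement of Theorem \ref{thm:all} is false for tables of order $6$.
\end{proposition}

\begin{proof}
Take the complete bipartite graph with parts $\{1,2,3\}$ and $\{4,5,6\}$, delete the edge between $3$ and $6$, and let $d$ be the graph distance. For $K \ge 1$, the table $a_i = 1$, $s_{ij}^\pm = K^{d(i,j)}$ is admissible. Suppose that sets $A_1, \dots, A_6$ realize it at scale $N$, up to constant factors independent of $K$. Let $x_i$ be independent uniform elements of $A_i$, and for nonempty $I \subset \{1, \dots, 6\}$ put $h(I) = H(\sum_{i \in I} x_i) - \log N$, where $H$ is Shannon entropy. Then $h$ is monotone, and $h(\{i\}) = O(1)$.

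We claim that $h(\{i,j\}) = d(i,j)\log K + O(1)$ for $i \ne j$. The upper bound holds because $x_i + x_j \in A_i + A_j$. For the lower bound we use the standard energy argument from \cite[Chapter 2]{TV}. The variables $x_i + x_j$ and $x_i - x_j$ have the same collision probability, and it is at least $e^{-H(x_i+x_j)}$. So for some $z$, the set $F = A_i \cap (A_j + z)$ has $\abs F \ge \abs{A_i}\abs{A_j} e^{-H(x_i + x_j)}$. By \eqref{eq:triangle},
\[
	\abs F \abs{A_i - A_j} \le \abs{A_i - F}\abs{F - A_j} \le \abs{A_i - A_i}\abs{A_j - A_j} \ll \abs{A_i}\abs{A_j}.
\]
Hence $\abs{A_i - A_j} \ll e^{H(x_i+x_j)}$, as claimed.

Recall the inequality of Kaimanovich and Vershik \cite{KV}: independent random variables $u, v, w$ satisfy $H(u+v+w) + H(w) \le H(u+w) + H(v+w)$. If $d(i,k) = 2$ and $j$ is a common neighbor of $i$ and $k$, it gives
\[
	h(\{i,j,k\}) \le h(\{i,j\}) + h(\{j,k\}) - h(\{j\}) = h(\{i,k\}) + O(1).
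\]
A second application, with $w = x_i + x_k$, shows that $h(I \cup \{j\}) \le h(I) + O(1)$ whenever $i, k \in I$. Now start from $I = \{1,3\}$. We may add $4$ and $5$, then their common neighbor $2$, and then $6$, which is a common neighbor of $1$ and $2$. Therefore $h(\{1, \dots, 6\}) \le 2\log K + O(1)$. But $h(\{3,6\}) = 3\log K + O(1)$, which is a contradiction for large $K$.
\end{proof}


\section{Sum-difference exponents} \label{sec:exponents}

In the previous section the size of $q$ did not matter, since it was absorbed into the scale $N$. For the exponents $\rho_+$ and $\theta$ it does matter, and we need the most efficient possible version of Lemma \ref{lem:gadget}. This efficiency is measured by $\rho$.

\begin{theorem} \label{thm:exponents}
For every $K > 1$ we have $\theta = 2 - 1/\rho$. Moreover,
\[
	\rho_+ \ge \frac{3\rho - 2}{2\rho - 1} \qquad \text{and} \qquad \rho \ge \rho_- > 1.2725.
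\]
In particular, $\theta > 1.214$ and $\rho_+ > 1.176$.
\end{theorem}

We prove the upper bound on $\theta$ first, then the two lower bounds in terms of $\rho$, and finally the numerical bound.

\subsection{Upper Bound}

By definition, $\abs{A-B} \le \abs{A+B}^\rho$ for all finite $A, B \subset \ZZ$. The idea is to apply this inequality to small windows of $A$.

\begin{lemma} \label{lem:window}
For all finite nonempty $A, B, W \subset \ZZ$,
\[
	\abs{A - B} \le \frac{\abs{W+B}}{\abs W}\, \abs{W - B}^{1 - 1/\rho}\, \abs{A+B}.
\]
\end{lemma}

\begin{proof}
For $z \in \ZZ$, let $A_z = A \cap (z + W)$. Each element of $A$ lies in $\abs W$ of the sets $A_z$. Each element of $A + B$ lies in at most $\abs{W+B}$ of the sets $A_z + B$. Therefore
\[
	\abs W \abs{A-B} \le \sum_z \abs{A_z - B} \qquad \text{and} \qquad \sum_z \abs{A_z + B} \le \abs{W+B}\abs{A+B}.
\]
To connect the two sums, note that
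\[
	\abs{A_z - B} = \abs{A_z - B}^{1 - 1/\rho} \abs{A_z - B}^{1/\rho} \le \abs{W - B}^{1-1/\rho} \abs{A_z + B}. \qedhere
\]
\end{proof}

Now suppose that $\abs{A+B} \le K\abs A$. Let $D = B - B$, and let $jD$ be its $j$-fold sum set, with $0D = \{0\}$. Fix a positive integer $n$. The Pl\"unnecke--Ruzsa inequality (see \cite{Ruzsa:survey, TV}) says that $\abs{nD} \le K^{2n}\abs A$. So there is some $0 \le j < n$ with
\[
	\abs{(j+1)D} \le K^2 \abs{A}^{1/n} \abs{jD}.
\]
Take $W = jD$. Both $W + B$ and $W - B$ lie in translates of $(j+1)D$, which is a subset of $nD$. Lemma \ref{lem:window} gives
\[
	\abs{A-B} \le K^2 \abs A^{1/n} \bigl(K^{2n} \abs A\bigr)^{1 - 1/\rho} \abs{A+B} \le K^{2n+2} \abs{A+B}^{2 - 1/\rho + 1/n}.
\]
Letting $\abs A \to \infty$ and then $n \to \infty$, we arrive at the following.

\begin{proposition} \label{prop:theta-upper}
$\theta \le 2 - 1/\rho$.
\end{proposition}

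\subsection{Lower Bound}

Efficient examples for $\rho$ live in high dimension, and their difference sets become very sparse when they are written as integers by base expansion. This loss is present in the earlier bounds for $\theta$. A random projection removes it. Ruzsa \cite{Ruzsa:more} used a similar projection to pass from the integers to cyclic groups.

\begin{lemma} \label{lem:compress}
Let $0 < \kappa < 1 - 1/\rho$. There are arbitrarily large $q$ and sets $Y, Z \subset [q]$ with
\[
	\abs{Y - Z} \ge q/4 \qquad \text{and} \qquad \abs{Y + Z} \le q^{1-\kappa}.
\]
\end{lemma}

\begin{proof}
Choose finite $U, V \subset \ZZ$ such that $s = \abs{U+V}$ and $d = \abs{U-V}$ satisfy $2 \le s < d^{1-\kappa}$. Let $n$ be large and let $q$ be a prime with $d^n \le q \le 2d^n$. Let $\varphi \colon \ZZ^n \to \ZZ/q\ZZ$ be a uniformly random homomorphism. Once $q$ exceeds the diameter of $U - V$, two distinct elements of the Cartesian power $(U-V)^n$ have the same image with probability $1/q$. So for some $\varphi$, the number of ordered pairs in $(U-V)^n$ with equal images is at most $d^n + d^{2n}/q \le 2d^n$. By the Cauchy--Schwarz inequality, $\abs{\varphi((U-V)^n)} \ge d^n/2 \ge q/4$.

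Let $Y, Z \subset [q]$ be the sets of representatives of $\varphi(U^n)$ and $\varphi(V^n)$. Then $Y - Z$ meets at least $q/4$ residue classes. The set $Y + Z$ meets at most $s^n$ classes, each at most twice, and $2s^n \le q^{1-\kappa}$ for large $n$.
\end{proof}

Fix $\kappa$ as in the lemma, take $q, Y, Z$ from it, and let $k = \floor{q^\kappa}$. We first insert these sets into the construction of \cite{GHR}. For an integer $L \ge 2/(K-1)$, put
\[
	A = \{-Lq, \dots, -1\} \cup \bigcup_{i=0}^{k-1} (Y + 2iq), \qquad B = Z.
\]
Then $\abs{A+B} \le (L+1)q + k\abs{Y+Z} \le (L+2)q \le K\abs A$. The translates $Y - Z + 2iq$ are disjoint, so $\abs{A - B} \ge kq/4$. Letting $q \to \infty$ gives $\theta \ge 1 + \kappa$, and $\kappa$ can be arbitrarily close to $1 - 1/\rho$.

\begin{proposition} \label{prop:theta-lower}
$\theta \ge 2 - 1/\rho$.
\end{proposition}

The same sets $Y$ and $Z$ produce MSTD sets. Consider
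\[
	S = \bigl([q] \x \{0\} \x \{0\}\bigr) \cup \bigl(Y \x [k] \x \{0\}\bigr) \cup \bigl((-Z) \x \{0\} \x [k]\bigr).
\]
Since $\abs Y, \abs Z \le \abs{Y+Z} \le q/k$, we have $\abs S \asymp q$. The thick piece and a thin piece have $\asymp qk$ sums and $\asymp qk$ differences, and any piece has $\ll qk$ sums and differences with itself. The two thin pieces have $\abs{Y+Z}k^2 \le qk$ differences but $\abs{Y-Z}k^2 \asymp qk^2$ sums. This proves the first statement below, and the second follows on letting $\kappa \to 1 - 1/\rho$ in $\rho_+ \ge (1+2\kappa)/(1+\kappa)$.

\begin{proposition} \label{prop:MSTD}
For every $0 < \kappa < 1 - 1/\rho$ there are arbitrarily large sets $S \subset \ZZ$ with
\[
	\abs{S - S} \asymp \abs S^{1+\kappa} \qquad \text{and} \qquad \abs{S+S} \asymp \abs S^{1 + 2\kappa}.
\]
Hence $\rho_+ \ge (3\rho-2)/(2\rho-1)$.
\end{proposition}

\subsection{Improving on the Simplex}

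The sets of \cite{HRY} consist of the vectors of nonnegative integers with bounded coordinate sum. We instead draw the coordinates from a smaller semigroup. Digit sets of this type have also appeared in the computer searches for $\theta$ \cite{repo}.

Let $\Gamma$ be a set of nonnegative integers that is closed under addition and contains $0$ and all large integers. For each $d \in \ZZ$ choose $u_d, v_d \in \Gamma$ with $u_d - v_d = d$, in such a way that $u_{-d} = v_d$. For $0 < x, y < 1$, define
\[
	f(x) = \sum_{u \in \Gamma} x^u, \qquad g(y) = \sum_{d \in \ZZ} y^{u_d + v_d}.
\]

\begin{lemma} \label{lem:semigroup}
If $g(x^t) > f(x)^t$ for some $0 < x < 1$ and $t > 0$, then $\rho_- > t$.
\end{lemma}

\begin{proof}
Put $y = x^t$, and let $d_1, \dots, d_n$ be independent random integers, each equal to $d$ with probability $y^{u_d+v_d}/g(y)$. By symmetry, $u_{d_1}$ and $v_{d_1}$ have the same mean $\lambda$, and it is finite because $u_d + v_d \ge \abs d$. Fix $\eta > 0$ and let
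\[
	S = \{w \in \Gamma^n : w_1 + \dots + w_n \le (\lambda + \eta)n\}.
\]
Every element of $S + S$ lies in $\Gamma^n$ and has coordinate sum at most $2(\lambda+\eta)n$. So
\[
	\abs{S+S} \le f(x)^n x^{-2(\lambda+\eta)n}.
\]

By the law of large numbers, for large $n$ both $\sum_i u_{d_i}$ and $\sum_i v_{d_i}$ are within $\eta n$ of $\lambda n$ with probability at least $1/2$. Each vector $(d_1, \dots, d_n)$ with this property belongs to $S - S$, and it has probability at most $y^{2(\lambda-\eta)n}/g(y)^n$. So
\[
	\abs{S-S} \ge \tfrac12\, g(y)^n y^{-2(\lambda-\eta)n}.
\]
Letting $n \to \infty$ and then $\eta \to 0$, we obtain
\[
	\rho_- \ge \frac{\log g(y) + 2\lambda t \log(1/x)}{\log f(x) + 2\lambda\log(1/x)} > t. \qedhere
\]
\end{proof}

If $\Gamma$ contains all nonnegative integers, we can take $f(x) = 1/(1-x)$ and $g(y) = (1+y)/(1-y)$, and $x = 1/2$ recovers the simplex exponent $\log(1+\sqrt2)/\log 2$. We take $\Gamma$ to be the semigroup generated by $4$ and $5$, which omits only $1, 2, 3, 6, 7, 11$. For $d \in \Gamma$ we use $(u_d, v_d) = (d, 0)$, and for the omitted values we use Table \ref{tab:gaps}.

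\begin{table}[ht!] \centering
\caption{Representations of the six gaps of $\Gamma$ as differences.\label{tab:gaps}}
\medskip
\begin{tabular}{ccccccc}
	\toprule
	$d$ & 1 & 2 & 3 & 6 & 7 & 11 \\
	\midrule
	$(u_d, v_d)$ & $(5,4)$ & $(10,8)$ & $(8,5)$ & $(10,4)$ & $(12,5)$ & $(15,4)$ \\
	$u_d + v_d$ & 9 & 18 & 13 & 14 & 17 & 19 \\
	\bottomrule
\end{tabular}
\end{table}

With these choices,
\begin{align*}
	f(x) &= \frac1{1-x} - \bigl(x + x^2 + x^3 + x^6 + x^7 + x^{11}\bigr), \\
	g(y) &= 2f(y) - 1 + 2\bigl(y^9 + y^{13} + y^{14} + y^{17} + y^{18} + y^{19}\bigr).
\end{align*}
Let $x = 0.85$ and $t = 1.2725$, so that $y = x^t = 0.813177\ldots$. Then $f(x) = 3.61497\ldots$ and $f(y) = 2.71344\ldots$, and the six powers of $y$ in the last bracket sum to $0.35230\ldots$. Hence
\[
	g(y) = 5.1315\ldots > 5.1308\ldots = f(x)^t,
\]
and Lemma \ref{lem:semigroup} applies.

\begin{proposition} \label{prop:simplex}
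$\rho_- > 1.2725$.
\end{proposition}

The inequality $\rho \ge \rho_-$ is immediate from the definitions, so Theorem \ref{thm:exponents} follows from Propositions \ref{prop:theta-upper}, \ref{prop:theta-lower}, \ref{prop:MSTD}, and \ref{prop:simplex}.


\section{Further remarks} \label{sec:conclusion}

Every admissible table of order $2$ is realized by sets, up to scale and constant factors, and this fails for order $6$. We do not know what happens for orders $3$, $4$, and $5$. It would also be interesting to find all the additional inequalities that hold for six sets.

We have not determined $\rho$. The semigroup generated by $4$ and $5$ was chosen because the calculation is short, and we have no reason to think that it is the best one. By Theorem \ref{thm:exponents}, any better example immediately improves the lower bounds on $\theta$ and $\rho_+$. In the other direction, the identity $\theta = 2 - 1/\rho$ shows that the two upper bounds $\rho \le 3/2$ and $\theta \le 4/3$ of \cite{GHR} are equivalent.

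Finally, consider the closure of the set of points
\[
	\left( \frac{\log\abs{S+S}}{\log\abs S},\ \frac{\log\abs{S-S}}{\log \abs S} \right),
\]
which was studied by Cutler, Pebody, and Sarkar \cite{CPS}. By Proposition \ref{prop:MSTD}, it contains $(1+2\kappa, 1+\kappa)$ for all $0 \le \kappa \le 0.214$. Replacing $-Z$ by $Z$ in that construction gives the mirror images $(1+\kappa, 1+2\kappa)$. Both segments lie on the boundary of the region, by \eqref{eq:triangle}. Is the whole region symmetric? A positive answer would give $\rho_+ = \rho_-$. Our constructions suggest that $\rho_+ < \rho_-$, so that differences keep an advantage over sums at the extreme, but we have not been able to prove this.


\begin{thebibliography}{99}

\bibitem{CPS} J.~Cutler, L.~Pebody, and A.~Sarkar, \emph{Sums, differences and dilates}, arXiv:2402.18297.

\bibitem{FP} G.~A.~Freiman and V.~P.~Pigarev, \emph{The relation between the invariants $R$ and $T$} (Russian), Kalinin. Gos. Univ., Moscow, 1973, 172--174.

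\bibitem{GGTW} B.~Georgiev, J.~G\'omez-Serrano, T.~Tao, and A.~Z.~Wagner, \emph{Mathematical exploration and discovery at scale}, arXiv:2511.02864.

\bibitem{Gerbicz} R.~Gerbicz, \emph{Sums and differences of sets (improvement over AlphaEvolve)}, arXiv:2505.16105.

\bibitem{GHR} K.~Gyarmati, F.~Hennecart, and I.~Z.~Ruzsa, \emph{Sums and differences of finite sets}, Funct. Approx. Comment. Math. \textbf{37} (2007), 175--186.

\bibitem{Haight} J.~A.~Haight, \emph{Difference covers which have small $k$-sums for any $k$}, Mathematika \textbf{20} (1973), 109--118.

\bibitem{HRY} F.~Hennecart, G.~Robert, and A.~Yudin, \emph{On the number of sums and differences}, Ast\'erisque \textbf{258} (1999), 173--178.

\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

\bibitem{Khan} T.~Khan, \emph{An explicit construction of large families of MSTD sets}, arXiv:2611.23338.

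\bibitem{Kravitz} N.~Kravitz, \emph{Inequalities among higher-order difference sets, or, remarks on a construction of Ruzsa}, arXiv:2606.27087.

\bibitem{LL} H.~Lin and S.~Li, \emph{Settling the optimal exponent relating sumsets and difference sets}, arXiv:2607.27199.

\bibitem{MO} G.~Martin and K.~O'Bryant, \emph{Many sets have more sums than differences}, Additive Combinatorics, CRM Proc. Lecture Notes, vol.~43, Amer. Math. Soc., 2007, 287--305.

\bibitem{MOS} S.~J.~Miller, B.~Orosz, and D.~Scheinerman, \emph{Explicit constructions of infinite families of MSTD sets}, J. Number Theory \textbf{130} (2010), 1221--1233.

\bibitem{PW} D.~Penman and M.~Wells, \emph{On sets with more restricted sums than differences}, Integers \textbf{13} (2013), A57.

\bibitem{Ruzsa:survey} I.~Z.~Ruzsa, \emph{Sumsets and structure}, Combinatorial Number Theory and Additive Group Theory, Birkh\"auser, 2009, 87--210.

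\bibitem{Ruzsa:more} I.~Z.~Ruzsa, \emph{More differences than multiple sums}, arXiv:1601.04146.

\bibitem{Staps} M.~Staps, \emph{The relative sizes of sumsets and difference sets}, Integers \textbf{15} (2015), A42.

\bibitem{repo} T.~Tao et al., \emph{Optimization constants in mathematics}, online repository, \url{https://github.com/teorth/optimizationproblems}.

\bibitem{TV} T.~Tao and V.~Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem{Zhao} Y.~Zhao, \emph{Constructing MSTD sets using bidirectional ballot sequences}, J. Number Theory \textbf{130} (2010), 1212--1220.

\bibitem{Zheng} F.~Zheng, \emph{Sums and differences of sets: a further improvement over AlphaEvolve}, arXiv:2506.01896.

\end{thebibliography}

\end{document}
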